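# Solitary waves at every admissible speed for the suspension bridge and Swift–Hohenberg equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $u''''+c^2u''+e^u-1=0$ has an even homoclinic solution for every $c\in(0,\sqrt2)$. This settles the Chen–McKenna conjecture. We also show that there are infinitely many homoclinic solutions for every such $c$. The same conclusions hold for the Swift–Hohenberg equation $u''''+qu''+u^3-u=0$ in the whole range $0<q<\sqrt8$. For general potentials, we remove "almost every" from a theorem of Marino and Mosconi on periodic solutions and find its optimal constant. The proofs use neither computer assistance nor a transversality assumption.

## 1. Introduction

We study
$$u''''+qu''+f(u)=0,\qquad F(t)=\int_0^t f(s)\,ds. \tag{1}$$
Throughout, $f$ is locally Lipschitz, of class $C^1$ near $0$, and $f(0)=0$. If $0<q<2\sqrt{f'(0)}$, the origin is a saddle-focus. A *homoclinic* is a nonzero solution with $(u,u',u'',u''')\to0$ as $x\to\pm\infty$. In this range of $q$ its decay is exponential. Two solutions are *distinct* if they are not translates of each other.

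For $q=c^2$, homoclinics are the solitary waves of speed $c$ of the beam equation $U_{tt}+U_{xxxx}+f(U)=0$. McKenna and Walter [MW] studied this suspension bridge model with $f(u)=(1+u)_+-1$. Chen and McKenna [CM] proposed $f(u)=e^u-1$ and found waves numerically. The Chen–McKenna conjecture (see also [BHMP, SW]) asserts that these waves exist for every $c\in(0,\sqrt2)$.

### Previous results

For $f(u)=e^u-1$, a homoclinic was known to exist:

- for almost every $c\in(0,\sqrt2)$, by Smets and van den Berg [SB];
- for $0<c<0.7427\ldots$, by Santra and Wei [SW];
- for $c^2\in[0.5,1.9]$, by a computer-assisted proof of van den Berg, Breden, Lessard and Murray [BBLM].

Breuer, Horák, McKenna and Plum [BHMP] proved by computer that there are at least 36 homoclinics at the single speed $c=1.3$.

For $u''''+qu''+u^3-u=0$, a homoclinic to $u=1$ was known for almost every $q\in(0,\sqrt8)$ [SB], and for $0<\sqrt q<0.9342\ldots$ [SW]. For both equations, normal form theory [IP] applies only near the upper end of the range.

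For the piecewise linear model, existence at all speeds is in [CM]. Champneys and McKenna [ChM] obtained infinitely many waves on a subinterval of speeds.

For general $F\in C^2$ with $F\ge0$, Marino and Mosconi [MM, Theorem 1.8] found a nontrivial periodic solution for almost every $q>0$ with
$$24\limsup_{t\to-\infty}F(t)/t^2<q^2<4f'(0).$$
They remarked that their constant is probably not optimal.

### New results

Call a homoclinic *primary* if it is even, its critical points are nondegenerate, and on $[0,\infty)$ its local maxima decrease strictly to $0$ while its local minima increase strictly to $0$.

**Theorem 1.**

(a) For every $c\in(0,\sqrt2)$, the equation $u''''+c^2u''+e^u-1=0$ has infinitely many distinct homoclinics satisfying
$$\frac4{c^4}-1<-\min u<\frac{200}{9c^4}.$$
One of them is primary.

(b) For every $q\in(0,\sqrt8)$, the equation $u''''+qu''+u^3-u=0$ has infinitely many distinct solutions homoclinic to $1$. For one of them, $u-1$ is primary.

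(c) For every $c\in(0,\sqrt2)$, the equation $u''''+c^2u''+(1+u)_+-1=0$ has infinitely many distinct homoclinics. One of them is primary.

The range in (a) is optimal for exponentially localized waves. For $c\ge\sqrt2$ all eigenvalues at the origin are imaginary, and for $c=0$ testing the equation with $u$ gives $u=0$. The amplitude was known to diverge as $c\to0$ (see [KS]). Part (a) shows that for our waves the depth has exact order $c^{-4}$.

Theorem 1 follows from two general results. Equation (1) conserves the energy
$$E=u'u'''-\tfrac12u''^2+\tfrac q2u'^2+F(u).$$
A *simple cycle* is a periodic solution with $E=0$ such that:

- it has exactly two critical points per period and is even about each;
- $\min u<0<\max u$, and $F>0$ on $[\min u,\max u]\setminus\{0\}$.

Its *action* is the integral over one period of
$$L(u)=\tfrac12u''^2-\tfrac q2u'^2+F(u).$$

**Theorem 2.** Let $q>0$ satisfy
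$$\frac{200}{9}\,\inf_{t\ne0}\frac{F(t)}{t^2}<q^2<4f'(0). \tag{2}$$

(i) Equation (1) has a simple cycle.

(ii) If every simple cycle has positive action, then (1) has a primary homoclinic and infinitely many distinct homoclinics.

Moreover, $200/9$ is optimal. With any smaller constant in (2), there may be no nonzero periodic solution and no homoclinic. This remains so if the infimum is replaced by $\limsup_{t\to-\infty}$.

**Theorem 3.** Let $0<q<2\sqrt{f'(0)}$ and $h(t)=2F(t)-tf(t)$. Let $b\in(0,\infty]$ be maximal such that $F>0$ on $(-b,0)$. Every simple cycle has positive action if either $h\ge0$ on $\mathbb R$, or both of the following hold.

(H1) For $t>0$, we have $f(t)\ge f'(0)t$ and $f(t)+f(-t)\ge0$.

(H2) There is a strictly increasing function $k:(0,b)\to(0,\infty)$ such that, for $0<t<b$,
$$h(t)+k(t)f(t)\ge0,\qquad h(-t)+k(t)f(-t)\ge0,\qquad h(-t)\ge0.$$

### Method

We shoot along the unstable manifold of $0$. If it contains no even solution, the oscillations of all its orbits grow monotonically forever. A barrier keeps them bounded, so they approach simple cycles. If these cycles have positive action, the trace of the unstable manifold on a Poincaré section encloses arbitrarily large area inside a bounded set, which is impossible. Positivity of the action is proved by reflecting the cycle across $u=0$.

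Several tools are classical. Shooting for homoclinics of (1) appears in [AT]. Following critical points on an energy level is the method of Peletier and Troy [PT]. The variable $|u'|^{3/2}$ and the twist property (5) appear in van den Berg and Vandervorst [BV]. The principle that one saddle-focus homoclinic generates many is due to Devaney [D] in the transverse case; see [B, BS] for weaker hypotheses. We prove everything we need from these sources. We do not address transversality or stability of the waves.

## 2. Solutions of zero energy

### Truncation

Assume (2), and fix $\kappa$ with
$$\max\Big\{0,\ 2\inf_{t\ne0}F(t)/t^2\Big\}<\kappa<\frac{9q^2}{100}.$$
Since $\kappa<f'(0)$, there is a maximal open interval $(\ell,r)\ni0$ on which $2F(t)>\kappa t^2$ for $t\neq0$. At least one endpoint is finite, and $2F(t)=\kappa t^2$ at each finite endpoint. Replacing $u$ by $-u$ if necessary, we assume $\ell>-\infty$.

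Modify $f$ outside the closure of $(\ell,r)$, keeping it locally Lipschitz, so that
$$F(t)>0\qquad\text{for all }t\ne0.$$
We prove Theorem 2(i) and (ii) using this modified equation. The solutions we produce, and the cycles to which we apply the hypothesis of (ii), take values in the closure of $(\ell,r)$. They therefore solve the original equation.

### Critical points

Let $E=0$, and consider an interval on which $u'\ne0$. For $w=|u'|^{1/2}$ we have $u'u'''-\frac12u''^2=2w^3w''$. Hence
$$w''+\frac q4w=-\frac{F(u)}{2w^3}\le0. \tag{3}$$
Also regard $y=|u'|^{3/2}$ as a function of $t=u$. Then $y_t=\frac32|u'|^{-1/2}u''$ and $y_{tt}=\frac32|u'|^{-5/2}(u'u'''-\frac12u''^2)$. Hence
$$y_{tt}=-\frac{3q}4\,y^{-1/3}-\frac32F(t)\,y^{-5/3}. \tag{4}$$
Where $F\geq 0$, the right side is increasing in $y$ and decreasing in $F$.

**Lemma 4.** Let $u$ be a nonconstant solution with $E=0$, on its maximal interval.

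(a) A zero of $u'$ is simple if $u\ne0$ there, and is exactly double if $u=0$ there.

(b) The zeros of $u'$ form a doubly infinite sequence tending to the two ends of the maximal interval. Consecutive zeros are at distance at most $2\pi/\sqrt q$.

(c) Suppose $u'(0)=0$ and $u(0)\ne0$. List the zeros of $u'$ *with multiplicity* as
$$\dots\le x_{-1}<x_0=0<x_1\le x_2\le\dots,$$
and put
$$a_n=u(x_n),\qquad p_n=u'''(x_n).$$
Then $x_n,a_n,p_n$ are continuous functions of such zero-energy initial data. They are locally Lipschitz where $a_n\ne0$.

*Proof.* (a) At a zero of $u'$ we have $u''^2=2F(u)$. If $u=0$ there, then $u''=0$, and $u'''\ne0$ by uniqueness.

(b) By (3) and Sturm comparison, an interval on which $u'\ne0$ has length at most $2\pi/\sqrt q$. On it, $w$ is positive and concave, hence bounded. So $u$ and $f(u)$ are bounded, and (1) then bounds $u''$ and $u'''$. Such an interval therefore cannot reach an end of the maximal interval. The zeros are isolated by (a).

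(c) We use the locally Lipschitz dependence of solutions on their data. Simple zeros persist and move in a locally Lipschitz way, and no zeros appear away from existing ones. It remains to show that a double zero persists as two zeros, counted with multiplicity.

Suppose $u'''>0$ at the double zero; the other sign is symmetric. Let $\tilde u$ be a nearby zero-energy solution. On a small fixed interval around the zero, $\tilde u'$ is strictly convex, is positive at the endpoints, and has an interior minimum. At that minimum $\tilde u''=0$, so
$$\tilde u'\,\big(\tilde u'''+\tfrac q2\tilde u'\big)=-F(\tilde u)\le0.$$
The bracket is positive, so the minimum of $\tilde u'$ is nonpositive. Thus $\tilde u'$ has exactly two zeros in the interval, counted with multiplicity. ∎

**Lemma 5 (comparison).** Let $u,\tilde u$ be zero-energy solutions for potentials $F,\tilde F$ that are positive away from $0$. Suppose both have a nondegenerate minimum of value $m$ at $x=0$, with
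$$F(m)=\tilde F(m),\qquad u'''(0)<\tilde u'''(0).$$
Let $M,\tilde M$ be their next critical values. If $\tilde F\le F$ on $[m,\min(M,\tilde M)]$, then $M<\tilde M$.

*Proof.* Put $g=\sqrt{2F(m)}=u''(0)=\tilde u''(0)$. With $t=u$ as variable,
$$\frac{d}{dt}u'^2=2u''=2g+2u'''(0)\sqrt{2(t-m)/g}+o(\sqrt{t-m})\qquad(t\downarrow m).$$
The same expansion holds for $\tilde u$. So $d=\tilde y-y$ vanishes at $m$ and is positive just to the right of $m$.

By (4), $d$ is convex as long as it is positive. It is therefore increasing up to $\min(M,\tilde M)$. Hence $\tilde y>0$ at that point, which means $M<\tilde M$. ∎

Apply Lemma 5 to $u(x_n+x)$ and $u(x_n-x)$, or to their negatives if $x_n$ is a maximum. This gives the twist property:
$$\text{if }x_n\text{ is simple, then}\quad\operatorname{sign}(a_{n+1}-a_{n-1})=\operatorname{sign}p_n. \tag{5}$$
When $p_n=0$, uniqueness shows that $u$ is even about $x_n$.

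**Lemma 6 (barrier).** Let $x_n$ be a simple zero of $u'$.

- If $x_n$ is a minimum, $p_n\ge0$ and $a_{n-1}\ge0$, then $a_n\ne\ell$.
- If $x_n$ is a maximum, $p_n\le0$ and $a_{n-1}\le0$, then $a_n\ne r$.

*Proof.* By symmetry it suffices to prove the first statement. Define $k_1>k_2>0$ by $k_1^2+k_2^2=q$ and $k_1^2k_2^2=\kappa$. The condition $\kappa<9q^2/100$ says exactly that $k_1>3k_2$. The function
$$\tilde u(x)=\ell\,\frac{k_2\cos k_1x+k_1\cos k_2x}{k_1+k_2}$$
is a zero-energy solution for $\tilde F(t)=\kappa t^2/2$, with a minimum of value $\ell$ at $0$. Its derivative is a positive multiple of
$$\sin\frac{(k_1+k_2)x}2\,\cos\frac{(k_1-k_2)x}2.$$
Since $k_1>3k_2$, the first positive zero of $\tilde u'$ is $\pi/(k_1-k_2)$. It is simple, and the value of $\tilde u$ there is
$$\ell\,\frac{k_1-k_2}{k_1+k_2}\cos\frac{\pi k_2}{k_1-k_2}<0.$$
Change $\tilde u'''(0)$ from $0$ to a small positive number. The energy is still zero, and the next critical value $\tilde M$ is still negative.

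Suppose $a_n=\ell$. We have $\tilde F\le F$ on $[\ell,0]$, with equality at $\ell$. Lemma 5, applied to $u(x_n-x)$ and $\tilde u$, gives $a_{n-1}<\tilde M<0$. This is a contradiction. ∎

## 3. Periodic solutions

Write the eigenvalues at the origin as $\pm\mu\pm i\nu$ with $\mu,\nu>0$. Then
$$\rho:=\mu^2+\nu^2=\sqrt{f'(0)},\qquad \nu^2-\mu^2=q/2.$$

### Proof of Theorem 2(i)

For $m\in[\ell,0)$, consider the solution with data $(m,0,\sqrt{2F(m)},0)$ at $x=0$. It is even and has zero energy. As $m\to0$, the function $u/|m|$ converges in $C^3_{\rm loc}$ to the solution of the linearized equation with data $(-1,0,\rho,0)$, namely
$$U=\frac\mu\nu\sinh\mu x\,\sin\nu x-\cosh\mu x\,\cos\nu x,\qquad U'=\frac\rho\nu\cosh\mu x\,\sin\nu x.$$
At its first positive critical point $\pi/\nu$ we have $U>0$ and $U'''<0$. So, for $m$ near $0$,
$$0<a_1<r,\qquad p_1<0. \tag{6}$$

Let $(m_1,0)\subset(\ell,0)$ be the maximal interval on which (6) holds. At $m=m_1$ we have $0\le a_1\le r$ and $p_1\le0$. We rule out three possibilities.

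- $m_1\ne\ell$, by Lemma 6, since $p_0=0$ and $a_{-1}=a_1\ge0$.
- $a_1\ne0$. Otherwise $x_1$ is a double zero of $u'$ with $u'>0$ to its left, which forces $p_1>0$.
- $a_1\ne r$, by Lemma 6.

By maximality, $p_1=0$. The solution is thus even about both $x_0$ and $x_1$. It is a simple cycle with values in $(\ell,r)$. ∎

### Optimality of $200/9$

Let $\|\cdot\|$ denote the $L^2$ norm over a period, or over $\mathbb R$. For smooth periodic $w>0$, put $Z=w''-\frac23w'^2/w$. Since $\int w''w'^2/w=\frac13\int w'^4/w^2$, we have $\|Z\|=\|w''\|$. Also $-\int wZ=\frac53\|w'\|^2$. Therefore
$$\tfrac53\|w'\|^2\le\|w\|\,\|w''\|. \tag{7}$$
Adding a small constant extends (7) to periodic $w\ge0$. Cutting off and periodizing extends it to smooth nonnegative $w\in H^2(\mathbb R)$.

Now fix $q>0$ and any $\theta>9q^2/100$. For large $K$, let
$$f(t)=\theta t+(K-\theta)(e^t-1).$$
Then $f'(0)=K$ and $\inf F(t)/t^2=\lim_{t\to-\infty}F(t)/t^2=\theta/2$. It suffices to show that, for large $K$, there is no nonzero periodic or homoclinic solution.

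If $u$ is such a solution, testing (1) with $u$ gives
$$\|u''\|^2+\theta\|u_-\|^2+K\|u_+\|^2\le q\|u'\|^2.$$
We use only this homogeneous inequality, so we may normalize $\|u'\|=1$. Let $w\geq 0$ be the mollification of $u_-=u_+-u$ at scale $\delta=K^{-1/8}$. Then $\|w\|\le\|u_-\|$, and
$$\|w''\|\le\|u''\|+C\delta^{-2}\|u_+\|,\qquad \|w'\|\ge1-\delta\|u''\|-C\delta^{-1}\|u_+\|,$$
where $C$ does not depend on the period. As $K\to\infty$, (7) gives, uniformly in $u$,
$$\frac53\le\|u_-\|\,\|u''\|+o(1)\le\frac{q}{2\sqrt\theta}+o(1).$$
This is impossible for large $K$, since $q/(2\sqrt\theta)<5/3$. ∎

## 4. Existence of a primary homoclinic

In Sections 4 and 5 we assume the hypotheses of Theorem 2(ii).

Let $\Sigma=\{(M,p):M>0\}$. For $z=(M,p)\in\Sigma$, let $u_z$ be the zero-energy solution with data $(M,0,-\sqrt{2F(M)},p)$ at $0$. For this solution, a simple zero $x_n$ is a maximum when $n$ is even and a minimum when $n$ is odd. Define
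$$\sigma_n=(-1)^{n+1}p_n,\qquad T(z)=(a_2,p_2),\qquad A(z)=\int_0^{x_2}L(u_z)\,dx.$$
By Lemma 4, these are continuous on $\Sigma$. At a simple zero $x_n$, property (5) reads
$$\operatorname{sign}\big[(-1)^{n+1}(a_{n+1}-a_{n-1})\big]=\operatorname{sign}\sigma_n. \tag{8}$$
So the oscillation grows when $\sigma_n>0$ and shrinks when $\sigma_n<0$.

### The unstable manifold

The unstable eigenspace is given by $u''=2\mu u'-\rho u$ and $u'''=2\mu u''-\rho u'$. Hence the local unstable manifold is a $C^1$ graph $(u'',u''')=(G,H)(u,u')$, with
$$G(t,0)=-\rho t+o(t),\qquad H(t,0)=-2\mu\rho t+o(t). \tag{9}$$
Solutions on it have zero energy.

Fix a small $\varepsilon>0$. For $0<s\le\varepsilon$, put $\zeta(s)=(s,H(s,0))\in\Sigma$. We write $u_s$, $a_n(s)$, $\sigma_n(s)$ for the objects attached to $\zeta(s)$. On $(-\infty,0]$, the solution $u_s$ stays in a small part of the local unstable manifold. By (9),
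$$\sigma_n(s)>0,\qquad(-1)^na_n(s)>0,\qquad \ell<a_n(s)<r\qquad(n\le0). \tag{10}$$

Let $\phi(s)=a_{-2}(s)$. Then $0<\phi(s)<s$ by (8), and $T\zeta(\phi(s))=\zeta(s)$. So $\phi$ is continuous and injective, and it tends to $0$ as $s\to0$. It is therefore increasing.

Put $\varepsilon'=\phi(\varepsilon)$ and $I=[\varepsilon',\varepsilon]$. Then
$$\sigma_n(\varepsilon')=\sigma_{n-2}(\varepsilon),\qquad a_n(\varepsilon')=a_{n-2}(\varepsilon). \tag{11}$$
The solutions $u_s$ with $s\in(\varepsilon',\varepsilon]$ are pairwise distinct. Indeed, if two were translates, one parameter would be an earlier maximum of the other solution. It would then equal $\phi^j(s)\le\varepsilon'$ for some $j\ge1$.

Let $N\ge1$ be the least index for which $\sigma_N$ vanishes somewhere on $I$. Set $N=\infty$ if there is no such index. By continuity, (10), (11) and induction,
$$\sigma_n>0\ \text{ on } I\qquad(n<N).$$
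If $N<\infty$, then $\sigma_N(\varepsilon')>0$ by (11). In this case let $s_0>\varepsilon'$ be the first zero of $\sigma_N$ in $I$, and put $J=[\varepsilon',s_0]$. If $N=\infty$, put $J=I$.

For all $s\in J$ and all integers $n\le N$, we claim that
$$(-1)^na_n>(-1)^na_{n-2}>0,\qquad \ell<a_n<r. \tag{12}$$
The first assertion follows by induction from (8) and (10). At each step it shows that $a_n\neq0$, so that $x_n$ is simple.

For the second assertion, (11) and induction give $a_n(\varepsilon')\in(\ell,r)$. Since $\sigma_n\ge0$ on $J$, Lemma 6 prevents the continuous function $a_n$ from reaching $\ell$ or $r$ on $J$. This proves (12).

If $N<\infty$, then $u_{s_0}$ is even about $x_N$. By (12), a translate of it is a primary homoclinic with values in $(\ell,r)$. So existence reduces to the following proposition.

**Proposition 7.** $N<\infty$.

*Proof.* Suppose $N=\infty$. Let $\Gamma$ be the curve obtained by following $\zeta((0,\varepsilon])$, then $T\zeta(I)$, then $T^2\zeta(I)$, and so on. These arcs join end to end by (11). The curve starts at the origin, is locally Lipschitz, and lies in $\{M>0,\ p<0\}$.

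The points of $\Gamma$ represent the maxima of the solutions $u_s$ with $s\in(\varepsilon',\varepsilon]$. These solutions are distinct and not periodic, so $\Gamma$ has no self-intersections. The map $T$ sends $\Gamma$ to itself, preserves its order, and strictly increases $M$.

**Step 1. The closure $\mathcal K$ of $\bigcup_{j\ge0}T^j\zeta(I)$ is a compact subset of $\Sigma$.**

By (12), there is $\delta>0$ with $|a_n(s)|\ge\delta$ for all $n\ge0$ and $s\in I$.

Let $n\ge1$ be odd, so that $a_n\in(\ell,-\delta]$ and $p_n>0$. The function $U(x)=u_s(x_n-x)$ increases from $a_n$ to $0$ on an interval $[0,X]$, with $X\le2\pi/\sqrt q$. On this interval $f(U)$ is uniformly bounded. So there is a constant $C$, independent of $n$ and $s$, such that
$$U''(0)\le C,\qquad U'''\le U'''+qU'=-p_n-\int_0^xf(U)\le C-p_n.$$
Hence $0\le U'(x)\le Cx-\frac12(p_n-C)x^2$. If $p_n>C$, this gives both $X\le2C/(p_n-C)$ and $\delta\le CX^2/2$. Thus $p_n$ is uniformly bounded.

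The states at these minima therefore lie in a compact set of zero-energy states with $u'=0$ and $u\ne0$. By Lemma 4(c), the following maxima $(a_{n+1},p_{n+1})$ are bounded. Since $M\ge\delta$ on $\mathcal K$, Step 1 is proved.

**Step 2. There are $c_0>0$ and $C_0$ such that**
$$\sum_{i=0}^{j-1}A(T^iz)\ge c_0j-C_0\qquad(z\in\mathcal K,\ j\ge1). \tag{13}$$

By continuity, $T\mathcal K\subset\mathcal K$. Moreover, on $\mathcal K$ we have $\sigma_n\ge0$, $(-1)^na_n\ge\delta$ and $\ell\le a_n\le r$ for all $n\ge0$.

Put $V=a_0-a_1$. By (8),
$$D:=V\circ T-V=(a_2-a_0)+(a_1-a_3)\ge0\quad\text{on }\mathcal K,$$
and $D(z)=0$ only if $p_1=p_2=0$. In that case $u_z$ is a simple cycle, so $A(z)>0$ by hypothesis.

By compactness, there are $\Lambda,c_0>0$ with $A+\Lambda D\ge c_0$ on $\mathcal K$. Sum this inequality along an orbit. The terms in $D$ telescope and $V$ is bounded, so (13) follows.

**Step 3. Action equals area.**

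For $z\in\Gamma$, let $\Gamma_z$ be the part of $\Gamma$ from the origin to $z$, and put
$$S(z)=-\int_{\Gamma_z}p\,dM.$$
We claim that
$$S(Tz)-S(z)=A(z). \tag{14}$$

Let $\tilde z$ be near $z$. Put $u=u_z$, $\psi=u_{\tilde z}-u_z$, $\Delta=x_2(\tilde z)-x_2(z)$ and $\eta=|\tilde z-z|$. Both $\Delta$ and the $C^3$ norm of $\psi$ near $[0,x_2]$ are $O(\eta)$. Integrating by parts and using (1),
$$A(\tilde z)-A(z)=\big[u''\psi'-(u'''+qu')\psi\big]_0^{x_2}+L(u)(x_2)\,\Delta+O(\eta^2).$$
Here $\psi'(0)=0$, and
$$\psi'(x_2)=-u''(x_2)\Delta+O(\eta^2),\qquad \psi(x_2)=a_2(\tilde z)-a_2(z)+O(\eta^2).$$
Since $E=0$, we have $L(u)(x_2)=u''(x_2)^2$. So the terms in $\Delta$ cancel, and
$$dA=p_0\,da_0-p_2\,da_2$$
almost everywhere along $\Gamma$. As $z\to0$ along $\zeta$, we have $A(z)\to0$, because $x_2\le4\pi/\sqrt q$. Integrating along $\Gamma_z$ gives (14).

**Step 4. The contradiction.**

For $j\ge1$, consider the part of $\Gamma$ from the origin to $T^j\zeta(\varepsilon)$. Let $z_j$ be its first point at which $M$ is maximal. Then $z_j\in T^j\zeta(I)$. Otherwise $Tz_j$ would lie on the same part and have larger $M$. Since $S$ is bounded on $\zeta(I)$, (13) and (14) give $S(z_j)\to\infty$.

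Close the arc $\Gamma_{z_j}$ by the vertical segment from $z_j$ to the axis $p=0$, followed by the segment of that axis back to the origin. By the choice of $z_j$, this is a rectifiable Jordan curve. The form $p\,dM$ vanishes on the two segments. By Green's theorem, $|S(z_j)|$ is the enclosed area.

By Step 1, all these curves lie in one bounded rectangle. So $S(z_j)$ is bounded, a contradiction. ∎

## 5. Infinitely many homoclinics

We show that every sufficiently short interval $I'=[s_0-\tau,s_0]\subset(\varepsilon',\varepsilon]$, with $\tau>0$, contains some $s\ne s_0$ for which $u_s$ is a homoclinic with values in $(\ell,r)$. Different parameters give distinct solutions, so this completes the proof of Theorem 2.

Choose $\eta>0$ with $[-\eta,\eta]\subset(\ell,r)$ and with the following property: any solution satisfying $|u|\le\eta$ from some point onward exists for all larger $x$ and tends to the origin. Such an $\eta$ exists. Indeed, the equation $u''''+qu''=-f(u)=O(\eta)$ excludes blow-up, and on unit intervals it bounds $u',u'',u'''$ by $C\eta$. The stable manifold theorem then applies.

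Since $u_{s_0}$ is even about $x_N$,
$$\sigma_n(s_0)=-\sigma_{2N-n}(s_0)<0\qquad(n>N). \tag{15}$$
Fix $n_0>N$ with $|a_{n_0}(s_0)|,\,|a_{n_0+1}(s_0)|<\eta$. If $I'$ is short enough, then for all $s\in I'$,
$$|a_{n_0}|,\,|a_{n_0+1}|<\eta,\qquad \sigma_{n_0},\,\sigma_{n_0+1}<0,\qquad u_s\big((-\infty,x_{n_0}]\big)\subset(\ell,r).$$

Let $N'>n_0+1$ be the least index beyond $n_0$ for which $\sigma_{N'}$ vanishes somewhere on $I'$. Set $N'=\infty$ if there is none. By (15) and continuity, $\sigma_n<0$ on $I'$ for $n_0\le n<N'$.

If $N'<\infty$, choose $s\in I'$ with $\sigma_{N'}(s)=0$. Then $s\ne s_0$ by (15). If $N'=\infty$, choose any $s\in I'\setminus\{s_0\}$.

For this $s$ and $n_0<n<N'$, the zero $x_n$ is simple. Otherwise it would coincide with $x_{n-1}$ or $x_{n+1}$. One of $\sigma_{n\pm1}$ would then equal $-\sigma_n>0$, whereas both are nonpositive.

So (8) applies, and $a_{n+1}$ lies between $a_{n-1}$ and $a_n$. By induction, $|a_n|<\eta$ for all integers $n$ with $n_0\le n\le N'$. There are two cases.

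- If $N'<\infty$, then $u_s$ is even about $x_{N'}$, so it is a homoclinic.
- If $N'=\infty$, then $|u_s|<\eta$ from $x_{n_0}$ onward, by Lemma 4(b). So $u_s$ is a homoclinic by the choice of $\eta$.

In both cases its values lie in $(\ell,r)$. ∎

The proof shows more precisely that there are either infinitely many distinct even homoclinics or a continuum of distinct homoclinics.

## 6. Positivity of the action: proof of Theorem 3

We now work with the unmodified $f$. Let $u$ be a simple cycle with range $[m,M]$, so that $-b<m<0<M$. Let $v(t)$ be the value of $|u'|$ where $u=t$.

Testing (1) with $u$ and with $1$ over a period gives
$$\int L(u)\,dx=\frac12\int h(u)\,dx,\qquad\int f(u)\,dx=0.$$
Hence, for every $\lambda\in\mathbb R$, the action equals
$$\int_m^M\frac{h(t)+\lambda f(t)}{v(t)}\,dt. \tag{16}$$

Suppose first that $h\ge0$. Then the action is positive unless $h\equiv0$ on $[m,M]$. In that case $F(t)=f'(0)t^2/2$ on $[m,M]$, so $u$ solves the linearized equation. This is impossible, because that equation has no nonzero bounded solution.

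Now assume (H1) and (H2).

**Step 1. We have $u''<0$ where $u=0$.**

Place the maximum of $u$ at $x=0$, and let $X$ be its first positive zero. Put $\omega=\sqrt{q/2}$ and $\xi=u''+\omega^2u$. Since $\omega^4<f'(0)$, (H1) gives
$$\xi''+\omega^2\xi=\omega^4u-f(u)\le0\quad\text{on }[0,X],$$
together with
$$\xi(0)=\omega^2M-\sqrt{2F(M)}<0,\qquad\xi'(0)=0.$$
Let $X_1=\min\{X,\pi/(2\omega)\}$. Variation of constants gives $\xi(x)\le\xi(0)\cos\omega x$ on $[0,X_1]$. In particular, $\xi<0$ on $[0,X_1)$.

Variation of constants for $u''+\omega^2u=\xi$ then gives
$$0\le u(X_1)<M\cos\omega X_1.$$
So $X_1<\pi/(2\omega)$, and therefore $X_1=X$. Hence $u''(X)=\xi(X)\le\xi(0)\cos\omega X<0$.

**Step 2. We have $|m|>M$, and $v(-t)>v(t)$ for $0<t<M$.**

Let $y=v^{3/2}$ and $d(t)=y(-t)-y(t)$ for $0\le t\le\min(M,|m|)$. Then $d(0)=0$, and $d'(0)=-2y'(0)>0$ by Step 1.

By (H1), we have $0\le F(-t)\le F(t)$ on this interval. So (4) shows that $d$ is convex as long as it is positive. It is therefore positive up to and including the right endpoint. If $|m|\le M$, we would have $d(|m|)=-y(|m|)\le0$. Hence $|m|>M$, and Step 2 follows.

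**Step 3. Choice of $\lambda$.**

Since $M<|m|<b$, we may take $\lambda=k(M)$ in (16). Put $g=h+\lambda f$. For $0<t<M$, (H2) and (H1) give
$$g(t)\ge(\lambda-k(t))f(t),\qquad g(-t)\ge(\lambda-k(t))f(-t)\ge-(\lambda-k(t))f(t).$$
By Step 2,
$$\frac{g(t)}{v(t)}+\frac{g(-t)}{v(-t)}\ge(\lambda-k(t))\,f(t)\Big(\frac1{v(t)}-\frac1{v(-t)}\Big)>0.$$

For $M<t<|m|$ we have $0<\lambda<k(t)$. So $g(-t)$ is a convex combination of $h(-t)$ and $h(-t)+k(t)f(-t)$, and both are nonnegative. Therefore (16) is positive. ∎

## 7. Proof of Theorem 1

In each case $\inf F(t)/t^2\le0$, so (2) holds for all $0<q<2\sqrt{f'(0)}$. By Theorem 2, it suffices to check the hypotheses of Theorem 3 and the bounds in (a).

### (a) The exponential model

Let $f(t)=e^t-1$ and $q=c^2$. Condition (H1) is clear. A direct computation gives
$$h(t)=-k(|t|)f(t),\qquad k(t)=t\coth(t/2)-2.$$
We have $k(0+)=0$ and
$$k'(t)=\frac{\sinh t-t}{2\sinh^2(t/2)}>0\qquad(t>0).$$
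So the first two inequalities in (H2) are equalities. The third holds because $f(-t)<0$ for $t>0$.

For the upper bound, put $t_0=200/(9q^2)$. Since $F(-t_0)<t_0$, we have $2F(-t_0)/t_0^2<9q^2/100$. Choose $\kappa$ in Section 2 between these two numbers. Then $\ell>-t_0$, so all the homoclinics we constructed satisfy $\min u>-t_0$.

For the lower bound, testing (1) with a homoclinic $u$ gives
$$\int_{\mathbb R}\Big(\frac{q^2}4u^2-uf(u)\Big)\,dx=\int_{\mathbb R}\Big(u''+\frac q2u\Big)^2dx>0.$$
So $f(u)/u<q^2/4<1$ at some point. At that point $u=-t<0$, and
$$\frac1{1+t}\le\frac{1-e^{-t}}t<\frac{q^2}4.$$
Thus $t>4/q^2-1$.

### (b) The Swift–Hohenberg equation

Replacing $u$ by $1+u$ gives (1) with
$$f(t)=t(t+1)(t+2),\qquad F(t)=\tfrac14t^2(t+2)^2,\qquad h(t)=-\tfrac12t^3(t+2).$$
Here $f'(0)=2$ and $b=2$. Condition (H1) holds because $f(t)\ge2t$ and $f(t)+f(-t)=6t^2$ for $t>0$.

Take $k(t)=t^2/(2(1+t))$, which is positive and strictly increasing. For $0<t<2$,
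$$h(t)+k(t)f(t)=0,\qquad h(-t)+k(t)f(-t)=\frac{t^4(2-t)}{1+t}>0,$$
and $h(-t)=\frac12t^3(2-t)>0$. So (H2) holds.

### (c) The piecewise linear model

For $f(t)=(1+t)_+-1$, we have $f'(0)=1$ and $h(t)=(-1-t)_+\ge0$. ∎
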